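# Radiation damping and its absence for kinks in double well potentials

Claude

*Autonomous unpublished manuscript*

**Significance.** A kink in a scalar field theory can vibrate. The vibration is expected to die out, because its overtones carry energy to infinity. We show that this loss can be switched off exactly, in all overtones at once, by minute changes of the potential near its minima. The resulting kink is orbitally stable, yet it has arbitrarily small, exponentially localized vibrations that last forever.

**Abstract.** We study the equation $\phi_{tt}-\phi_{xx}+W'(\phi)=0$ with an even double well potential $W$. We prove that every such potential, including that of the $\phi^4$ model, is a $C^2$ limit of smooth potentials whose kink is not asymptotically stable, even under odd Schwartz perturbations. For these potentials the nonlinear Fermi golden rule fails to all orders, and exact time-periodic solutions accumulate at the kink. The construction adapts the "sophons" with which Fefferman, Shapiro and Weinstein eliminated magnetic tunneling.

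---

Kinks are the simplest topological solitons. They are orbitally stable [HPW], and a basic problem is whether a slightly perturbed kink must return to rest. The main obstacle is an *internal mode*, a localized oscillation of the linearized equation. The nonlinearity couples this mode to the continuous spectrum, and the mode decays if a certain coupling coefficient is nonzero. This mechanism is the nonlinear Fermi golden rule [Si, SW].

Can an internal mode escape this damping altogether? The question goes back at least to Segur [Se], who looked for *wobbling kinks*, that is, exactly periodic solutions near a kink. To our knowledge, the sine-Gordon equation has been the only smooth model known to have them. It has no internal mode, and its kink is asymptotically stable under well localized perturbations.

In this article we answer the question affirmatively. We obtain a $C^2$-dense set of smooth double wells whose kinks fail to be asymptotically stable in every polynomially weighted Sobolev norm. These potentials are not analytic, and we make no claim about the $\phi^4$ equation itself.

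### Mathematical setup

**The kink.** We call $W\in C^\infty(\mathbb R)$ a *double well* if it is even, positive on $(-1,1)$, and satisfies $W(1)=W'(1)=0$ and $W''(1)>0$. The equation
$$\phi_{tt}-\phi_{xx}+W'(\phi)=0,\qquad (x,t)\in\mathbb R^2,\tag{1}$$
has a unique odd static solution $K(x)$ increasing from $-1$ to $1$. Examples are the $\phi^4$ potential $\frac14(1-\phi^2)^2$ and the sine-Gordon potential $1+\cos\pi\phi$.

**Internal modes.** The operator $\mathcal L=-\partial_x^2+W''(K)$ has essential spectrum $[W''(1),\infty)$. An internal mode is an eigenfunction $Y$ with eigenvalue $\omega^2\in(0,W''(1))$. When $4\omega^2>W''(1)$, the *golden rule coefficient* is $\int W'''(K)Y^2e\,dx$, where $e\neq0$ is a bounded odd solution of $\mathcal Le=4\omega^2e$. It is the first obstruction to continuing $K+aY\cos\omega t$ to a localized periodic solution in powers of $a$.

### Previous work

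- *Models without internal modes.* A general sufficient condition for asymptotic stability is given in [KMMV].
- *Models with an internal mode.* Decay is proved under a golden rule hypothesis in [KK, KM]. See [CDKP, CLY] for recent progress.
- *The sine-Gordon equation.* Its explicit wobbling kinks [Se] rule out asymptotic stability in the energy space; see [AMP]. They spread out as their amplitude shrinks, and asymptotic stability does hold in weighted spaces [CLL, LS, CL].
- *Localized periodic waves.* The sine-Gordon breather family is rigid under analytic perturbations [BMW, D]. Periodic solutions exist for certain discontinuous potentials [BIK]. Tuning a potential to suppress a few overtones of an oscillon is discussed in [CG].

The model positive result is due to Kowalczyk, Martel and Muñoz [KMM].

**Theorem 1:** *(Damping of the $\phi^4$ kink.)* Let $W=\frac14(1-\phi^2)^2$. If the data of [1] are odd and sufficiently close to $(K,0)$ in $H^1\times L^2$, then $(\phi,\phi_t)\to(K,0)$ in $H^1\times L^2$ of every bounded interval as $t\to\infty$.

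### Kinks that are not damped

Our main result shows that this conclusion can fail for much better data.

**Theorem 2:** *(Double wells with undamped kinks.)* Let $W_0$ be a double well and let $\eta>0$. There is a double well $W$, with kink $K$, such that the following hold.

1. *Closeness to $W_0$:* $\|W-W_0\|_{C^2(\mathbb R)}<\eta$, and $W=W_0$ outside the $\eta$-neighborhood of $\{\pm1\}$.
2. *Failure of the golden rule to all orders:* $K$ has an odd internal mode $Y$ with some frequency $\omega$. Equation [1] has a formal solution $K+aY\cos\omega t+\sum_{m\ge2}a^m\psi_m(x,t)$, in which every $\psi_m$ is $2\pi/\omega$-periodic in $t$ and decays exponentially in $x$.
3. *Exact wobbling kinks:* There are nonzero numbers $a_j\to0$ and smooth solutions $\phi_j$ of [1], odd in $x$ and $2\pi/\omega$-periodic in $t$, with $\partial_x\phi_j(0,t)=\mathrm{const}+a_j\cos\omega t$. For some $c>0$ and every multi-index $\alpha$,
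$$|\partial_{x,t}^\alpha(\phi_j-K)|\le C_\alpha|a_j|e^{-c|x|}.$$
4. *Absence of asymptotic stability:* The data of $\phi_j$ tend to $(K,0)$ in the Schwartz topology, but no $\phi_j$ converges in $H^1(-1,1)$ as $t\to\infty$.

Part 4 is immediate from part 3.

### Exact control of the radiation

Theorem 2 rests on a gluing statement for the tail of the kink. For $0<\kappa<1/4$ put
$$\omega^2=1-\kappa^2,\qquad k_n=\sqrt{n^2\omega^2-1}\quad(n\ge2).$$
Let $\theta\in\mathbb T=\mathbb R/2\pi\mathbb Z$. All solutions and Cauchy data below are real and even in $\theta$. We regard the *free equation*
$$V_{\xi\xi}=\omega^2V_{\theta\theta}+V$$
as an evolution in $\xi$. Its $n$th Fourier mode is spanned by $e^{\pm\mu_n\xi}\cos n\theta$, where $\mu_0=1$, $\mu_1=\kappa$, and $\mu_n=ik_n$ for $n\geq2$. The tail of a wobbling kink is modeled on the free solution
$$V_*(\xi,\theta)=e^{-\xi}-e^{-\kappa\xi}\cos\theta .$$

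Let $e_1=e^{-\kappa\xi}\cos\theta$, and let $e_n=e^{ik_n\xi}\cos n\theta$ for $n\ge2$. The *radiation coordinates* of $V$ at $\xi$ are
$$\pi_n(V)=\int_{\mathbb T}(V_\xi e_n-V\partial_\xi e_n)\,d\theta,\qquad n\ge1.$$
They determine the coefficient of $e^{\kappa\xi}\cos\theta$ and the Cauchy data of every mode $n\ge2$. The sequence $\pi(V)$ belongs to the space $\mathfrak s$ of sequences $z$, with $z_1$ real, for which all the norms
$$\|z\|_\sigma^2=|z_1|^2+\sum_{n\ge2}k_n^{2\sigma}|z_n|^2$$
are finite. Spaces of smooth functions are graded by their $C^k$ norms.

**Theorem 3:** *(The nonlinearity controls all overtones.)* For every sufficiently small $\kappa>0$ there are a compact interval $I\subset(-2,0)$, a number $\xi_+>0$ with $\inf_{\xi\ge\xi_+}V_*>\max I$, and an integer $r$, with the following property.

For $(N,D,z)$ near zero in $C^\infty([-2,5])\times C^\infty_{\rm even}(\mathbb T)^2\times\mathfrak s$, there is a smooth $G$ supported in $I$ such that the solution of
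$$V_{\xi\xi}=\omega^2V_{\theta\theta}+V+N(V)+G(V),\qquad (V,V_\xi)=(V_*,\partial_\xi V_*)+D\ \text{ at }\xi=-1,\tag{2}$$
exists up to $\xi_+$ and satisfies $\pi(V)=z$ there. The function $G$ depends continuously on $(N,D,z)$, and
$$\|G\|_{C^k}\le C_k\|(N,D,z)\|_{k+r}\quad\text{for all }k.\tag{3}$$

### Ideas underlying the proofs

Fefferman, Shapiro and Weinstein [FSW] cancel a magnetic tunneling amplitude by adding tiny bumps, which they call *sophons*, far out in the tail of a potential well. A sophon can compete with the whole well because its position amplifies its effect exponentially. Its position also sets the phase of its contribution. We borrow this idea and its name.

Our sophons are bumps in the nonlinearity, placed at field values very close to the vacuum. The kink approaches the vacuum like $e^{-x}$, while the internal mode decays only like $e^{-\kappa x}$. A sophon that the kink meets at $x=X$ therefore affects the radiation of order $a^M$ with an amplification $e^{M(1-\kappa)X}$. A sequence of them removes the radiation to all orders.

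An error smaller than every power of $a$ remains, in infinitely many overtones. Far out, however, the vibrating field overshoots the vacuum and takes values that the kink never takes. We put a second kind of sophon at those values. It changes neither the kink nor the formal series, and much smaller vibrations never reach it. The corresponding level curves of the field are tangent to light rays, so this sophon can emit every overtone with a prescribed amplitude and phase. That is the content of Theorem 3.

We also use the classical device of treating $x$ as the evolution variable; see [We].

## Proof of Theorem 2

We assume Theorem 3, which is proved in the next section. Fix a small irrational $\kappa$. After rescaling $(x,t)$ we may assume $W_0''(1)=1-2\kappa^2$. Put
$$v=1-\phi,\qquad \theta=\omega t,\qquad F(v)=W(1-v),\qquad f=F'.$$
We will change $F$ only near $v=0$, and we always make the symmetric change of $W$ near $\phi=-1$.

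Let $v^a$ solve
$$v_{xx}=\omega^2v_{\theta\theta}+f(v),\qquad v(0,\theta)=1,\qquad v_x(0,\theta)=-\sqrt{2W(0)-a^2/2}-a\cos\theta .\tag{4}$$
By uniqueness, $1-v^a$ is odd in $x$, so it suffices to study $x\ge0$. The quantity
$$\mathcal E=\frac1{2\pi}\int_{\mathbb T}\Big(\tfrac12v_x^2+\tfrac12\omega^2v_\theta^2-F(v)\Big)d\theta$$
is independent of $x$, and our data give $\mathcal E=0$. For a free solution with zeroth mode $A_-e^{-x}+A_+e^x$ and first mode $(B_-e^{-\kappa x}+B_+e^{\kappa x})\cos\theta$,
$$\mathcal E=-2A_-A_+-\kappa^2B_-B_++(\text{a quadratic form in the modes }n\ge2).\tag{5}$$

### Step 1: A weakly bound internal mode

Let $0\le\beta\le1$ be a smooth cutoff, equal to one on $[-1,1]$ and supported in $[-2,2]$. With $F_0(v)=W_0(1-v)$, set
$$F_X(v)=F_0(v)+\beta(e^Xv)\big(\tfrac12v^2-F_0(v)\big).$$
This defines a double well at $C^2$ distance $O(\kappa^2+e^{-X})$ from $W_0$.

Consider its operator $\mathcal L$ on odd functions. The essential spectrum is $[1,\infty)$, so there are finitely many eigenvalues below $\omega^2$. As $X\to\infty$, the potential of $\mathcal L$ is close to $1-2\kappa^2<\omega^2$ on longer and longer intervals. By min–max, the number of those eigenvalues tends to infinity. The potential depends continuously on $X$ in $L^\infty$. Hence $\omega^2$ is an eigenvalue for some arbitrarily large $X$.

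Fix such an $X$ and put $f_1=F_X'$. Then $f_1(v)=v$ near zero.

### Step 2: Removing the radiation order by order

Let $v_m$ be the Taylor coefficients of $v^a$ at $a=0$. Then $v_0=1-K$, and $v_m$ contains only the modes $n\le m$ with $n\equiv m\pmod2$. Thus $(v_0,\dots,v_M)$ solves a finite system of ODEs. Wherever $f(v)=v$ near $v_0(x)$, each $v_m$ is a free solution.

Call $f$ *$M$-good* if $f(v)=v$ near zero and, for large $x$, each of $v_0,\dots,v_M$ is a combination of $e^{-x}$ and $e^{-\kappa x}\cos\theta$. By Step 1, $f_1$ is $1$-good.

**Lemma 1:** Let $M\ge2$ and let $f$ be $(M-1)$-good. There is $g\in C_c^\infty((0,\infty))$, with $\int g=0$, such that $f+g$ is $M$-good. We can make $\|g\|_{C^{\lfloor M/2\rfloor}}$ arbitrarily small and $\operatorname{supp}g$ arbitrarily close to zero.

*Proof.* For large $x$,
$$\sum_{m\le M}a^mv_m=\sum_{m\le M}a^m\big(A_me^{-x}-B_me^{-\kappa x}\cos\theta\big)+a^M\rho .$$
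Here $A_0>0$, $B_0=0$, $B_1\ne0$, and $\rho$ collects the growing and oscillating terms. By [5] at order $a^M$, there is no term $e^x$ in $\rho$. Hence $\rho=O(e^{\kappa x})$.

For large $X$ set
$$\xi=x-X,\qquad\delta=A_0e^{-X},\qquad V=v/\delta,\qquad b=aB_1e^{-\kappa X}/\delta .$$
As $X\to\infty$, the $M$-jet in $b$ of the Cauchy data of $V$ at $\xi=-1$ tends to that of
$$e^{-\xi}-be^{-\kappa\xi}\cos\theta.\tag{6}$$
The radiation coordinates of this jet are $O(e^{(1+\kappa-M(1-\kappa))X})$.

Take $g(v)=\delta G(v/\delta)$ with $G\in C_c^\infty((1,2))$. The radiation coordinates of the jet at $\xi=1$ depend smoothly on $G$ and on the incoming jet, through a map that is independent of $X$. We compute its derivative in $G$, at $G=0$ and at the jet [6].

The variation of order $m$ solves the free equation with source
$$\frac{1}{m!}\,G^{(m)}(e^{-\xi})\,(-e^{-\kappa\xi}\cos\theta)^m .$$
Every allowed mode occurs in $\cos^m\theta$ with a positive coefficient. Let $\mu=\kappa$ if $n=1$, and $\mu=\pm ik_n$ if $n\ge2$. The coefficient of $e^{\mu\xi}\cos n\theta$ produced at order $m$ is then a nonzero multiple of
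$$\int G^{(m)}(u)\,u^{m\kappa+\mu-1}du=(-1)^m\prod_{l=1}^m(m\kappa+\mu-l)\int G(u)\,u^{m(\kappa-1)+\mu-1}du .$$
The product is nonzero, because $\kappa$ is irrational and $k_n\neq0$. The exponents on the right are $(m+1)(\kappa-1)$ and $m(\kappa-1)-1\pm ik_n$. They are distinct and nonzero, so these functionals together with $\int G$ are linearly independent. Hence the derivative is an isomorphism on some finite-dimensional space of real functions $G$ with $\int G=0$.

The implicit function theorem gives a unique small $G$ in that space which annihilates the outgoing radiation coordinates. It equals zero when the incoming radiation coordinates vanish, so it is bounded by a constant times their size. Therefore
$$\|g\|_{C^k}\le C_{M,k}\,e^{(k+\kappa-M(1-\kappa))X}.$$
This tends to zero for $k\le M/2$, since $\kappa<1/4$.

Because $\int g=0$, we still have $\mathcal E=0$. Beyond the sophon, [5] now gives $A_-A_+=O(a^{M+1})$, with $A_-\ne0$ at $a=0$. Thus the terms $e^x$ also vanish through order $M$. ∎

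Apply the lemma for $M=2,3,\dots$, with disjoint supports decreasing to zero and with norms at most $\gamma2^{-M}$, where $\gamma$ is small. The limit $f_\infty$ is smooth. The function $f_\infty(v)-v$ vanishes for small $v\le0$, so it is flat at zero. The corresponding potential is a double well, as close as we wish in $C^2$ to that of Step 1.

### Step 3: The solution up to the tail

Now use $f_\infty$ in [4]. We have $v_0=O(e^{-x})$, and each $v_m$ grows at most exponentially. By flatness, $v_m$ solves the free equation with a source that is $O(e^{-px})$ for every $p$. Its variation-of-constants coefficients therefore converge faster than any exponential.

The growing and oscillating coefficients vanish in all sufficiently distant gaps between sophons, so their limits are zero. With new constants $A_m,B_m$, we obtain
$$v_m=A_me^{-x}-B_me^{-\kappa x}\cos\theta+O(e^{-px})\quad\text{for every }p,\tag{7}$$
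and likewise for all derivatives. This gives part 2 of Theorem 2. All later changes of $f$ will be supported in $v\le0$ and will not affect the $v_m$.

A nonzero solution of a linear ODE with bounded coefficients cannot decay faster than every exponential. Hence $A_0>0$ and $B_1\ne0$, while $B_0=0$. Replacing $a$ by $-a$ if necessary, we assume $B_1>0$ and take $a>0$.

By Borel's lemma, choose smooth functions $A(a),B(a)$ with Taylor coefficients $A_m,B_m$. Define $x_a$, $\delta$ and $V$ by
$$A(a)e^{-x_a}=B(a)e^{-\kappa x_a}=\delta,\qquad V(\xi,\theta)=\delta^{-1}v^a(x_a+\xi,\theta).$$
Then $\delta\asymp a^{1/(1-\kappa)}$, and $x_a\le2|\log a|$ for small $a$.

The sum $\sum_{m\le M}a^mv_m$ solves [4] up to errors $O(a^{M+1})$ in each $C^k$ norm, uniformly in $x\ge0$. The energy inequality and Gronwall's lemma bound its distance from $v^a$ in $H^k(\mathbb T)$ by $C_{M,k}a^{M+1}e^{C_kx}$, as long as this is at most one. For small $a$, the rate $C_k$ does not depend on $M$. The same holds for $x$-derivatives. Since $M$ is arbitrary, [7] gives two conclusions.

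**(i)** The Cauchy data $D$ of $V-V_*$ at $\xi=-1$ are $O(\delta^\infty)$. This means that each of their norms is $O(\delta^p)$ for every $p$.

**(ii)** On $0\le x\le x_a-1$ we have $0<v^a<3/2$ and $|\partial^\alpha(v^a-v_0)|\le C_\alpha ae^{-\kappa x}$.

For the positivity in (ii), use $v^a\to v_0$ when $x$ is bounded. When $x$ is large, use $B(a)e^{-\kappa x}\le e^{\kappa-1}A(a)e^{-x}$.

By (ii), changes of $f$ in $v\le0$ do not affect this part of the solution.

### Step 4: One exact wobbling kink

We must allow for sophons that will be added for smaller amplitudes. Let $g^\flat$ be smooth and vanish for $v\ge0$, and put
$$N(V)=\delta^{-1}(f_\infty+g^\flat)(\delta V)-V,\qquad V\in[-2,5].$$
This function is flat at zero. If $g^\flat=0$, it is $O(\delta^\infty)$.

*Decaying solutions.* Fix a small closed disc $\mathbb D\subset\mathbb R^2$ centered at $(1,1)$, and an integer $\nu>2/\kappa$. Let $\mathcal S(\xi)$ multiply the $n$th mode by $\sinh(\mu_n\xi)/\mu_n$. It maps $H^k(\mathbb T)$ to $H^{k+1}(\mathbb T)$ with norm $O(e^{|\xi|})$. For $\lambda\in\mathbb D$ and $\xi\ge\xi_+$, we solve
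$$V^\lambda=\lambda_1e^{-\xi}-\lambda_2e^{-\kappa\xi}\cos\theta+w,\qquad w(\xi)=\int_\xi^\infty\mathcal S(\xi'-\xi)\,N(V^\lambda(\xi'))\,d\xi'.\tag{8}$$
Flatness gives $|N^{(l)}(V)|\le\|N\|_{C^{l+\nu}}|V|^\nu$. So [8] is a contraction in the norm $\sup_\xi e^{2\xi}\|w(\xi)\|_{H^1}$ when $\|N\|_{C^{\nu+2}}$ is small.

The gain of one derivative then shows inductively that $w$ is smooth and depends continuously on $(\lambda,N)$. Its derivatives of order at most $k$ are $O(\|N\|_{C^{k+\nu+2}}e^{-2\xi})$ while that norm stays bounded. The function $V^\lambda$ solves the equation in [2] with $G=0$, and has $\mathcal E=0$. For $\mathbb D$ and $N$ small it stays above $I$. It therefore solves that equation for every $G$ supported in $I$.

**Lemma 2:** Fix $k$ and $\gamma>0$. For every sufficiently small $a>0$ there are $k'$ and $\gamma'>0$ with the following property. If $\|g^\flat\|_{C^{k'}}\le\gamma'$, then there is a smooth $g$, supported in $\delta I$, such that:

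- $\|g\|_{C^k}\le\gamma$;
- for $f=f_\infty+g^\flat+g$, the solution $v^a$ stays above $-2\delta$, and $V=V^\lambda$ on $\xi\ge\xi_+$ for some $\lambda\in\mathbb D$.

Moreover, for fixed $a$, each $\|g\|_{C^i}$ is bounded in terms of $\|g^\flat\|_{C^{i+r'}}$, where $r'$ depends only on $\kappa$.

*Proof.* For $\lambda\in\mathbb D$, apply Theorem 3 with $D$ from (i) and with $z=\pi(V^\lambda)$ at $\xi_+$. Call the resulting control $G_\lambda$ and the resulting solution $\tilde V^\lambda$.

If $g^\flat=0$, then $N$, $D$ and $z$ are $O(\delta^\infty)$, uniformly in $\lambda$. By [3], so are $G_\lambda$ and $\tilde V^\lambda-V_*$. Only finitely many smallness conditions are used below. For fixed small $a$, they persist when $g^\flat$ is small in a suitable $C^{k'}$.

Given Cauchy data at $\xi_+$, let $\zeta\in\mathbb R^2$ be the coefficients of $e^{-\xi}$ and $-e^{-\kappa\xi}\cos\theta$ in the free solution with those data. The continuous map
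$$\lambda\mapsto\lambda-\zeta(V^\lambda)+\zeta(\tilde V^\lambda)$$
is uniformly close to the constant $(1,1)$. By Brouwer's theorem it has a fixed point in $\mathbb D$.

For this $\lambda$, the two sets of Cauchy data at $\xi_+$ can differ only in the coefficient of $e^\xi$. Thus they differ by $(s,s)$ for a small constant $s$. Both have $\mathcal E=0$. The control $G_\lambda$ does not contribute to $\mathcal E$ there, since the values lie above $I$. In the rescaled variables, the derivative of $\mathcal E$ in the direction $(1,1)$ is the mean of $V_\xi-V-N(V)$, which is close to $-2\lambda_1e^{-\xi_+}\ne0$. Hence $s=0$, and the two solutions join.

Take $g(v)=\delta G_\lambda(v/\delta)$. The bounds on $g$ follow from [3] and the bounds on $w$. ∎

### Step 5: Infinitely many wobbling kinks

Choose $a_1>a_2>\dots\to0$ inductively by Lemma 2, with associated numbers $\delta_j,k'_j,\gamma'_j$. We require that $\delta_jI$ lie below $-2\delta_{j+1}$. We also require that every sophon $g_l$ supplied by the lemma at amplitude $a_l$ satisfy
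$$\|g_l\|_{C^{l^2}}\le\gamma2^{-l},\qquad \|g_l\|_{C^{k_j'}}\le\gamma_j'2^{-l}\quad(j<l).\tag{9}$$

For each $J$, construct $g^J_J,g^J_{J-1},\dots,g^J_1$ in this order, using $g^\flat=\sum_{j<l\le J}g^J_l$ at stage $j$. The $j$th solution never reaches the sophons with smaller index. So all $J$ solutions decay for the single nonlinearity $f_\infty+\sum_{j\le J}g_j^J$.

We claim that $g^J_j$ is bounded in every $C^k$, uniformly in $J$. Choose $l_0$ such that $l^2\ge k+r'l$ for $l\ge l_0$. By [9], the sum over $l\geq l_0$ is bounded in $C^{k+r'l_0}$. Downward induction, using the last assertion of Lemma 2, then bounds $g^J_l$ in $C^{k+r'l}$ for each $l<l_0$. This proves the claim.

Along a subsequence, each $g^J_j$ converges in $C^\infty$ to some $g_j$, and the corresponding parameters $\lambda$ converge. By [9], $f=f_\infty+\sum g_j$ is smooth, and $f(v)-v$ is flat at zero. By continuous dependence, the matching in Lemma 2 holds for this $f$ and every $a_j$.

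Finally, add one small bump that makes the total integral of the changes in $v<0$ equal to zero. We put it in a fixed interval of negative values where $f_1(v)=v$. Taking $a_1$ small ensures that none of our solutions reaches it. For small $\kappa$, large $X$ in Step 1, and small $\gamma$, the resulting $W$ satisfies part 1.

By flatness, $\delta_j^{-1}f(\delta_jV)-V\to0$ in $C^\infty([-2,5])$. The rescaled solutions therefore satisfy $|\partial^\alpha V|\le C_\alpha e^{-\kappa\xi}$ for $\xi\ge-1$, uniformly in $j$. On this range,
$$\delta_je^{-\kappa\xi}=B(a_j)e^{-\kappa x}\qquad\text{and}\qquad|\partial^\alpha v_0|\le C_\alpha\delta_je^{-\xi}.$$
Together with (ii), this proves part 3 for $\phi_j(x,t)=1-v^{a_j}(x,\omega t)$. ∎

## Proof of Theorem 3

We use the following form of the Nash–Moser theorem [H, Theorem III.1.1.3].

**A theorem on tame maps.** Let $P$ be a smooth tame map between tame Fréchet spaces, defined near zero, with $P(0)=0$. Suppose that $DP$ has a smooth tame family of right inverses near zero. Then $P$ has a smooth tame local right inverse $Q$ with $Q(0)=0$.

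Write $q=(G,N,D)$, and let $\Psi(q)$ be the value of $\pi(V)$ at $\xi_+$ for the solution of [2]. Our spaces are tame [H, II.1.3]. The energy and composition estimates for [2] and its variational equations show that $q\mapsto V$ and $\Psi$ are smooth tame. Also $\Psi(0)=0$.

It suffices to find a smooth tame right inverse of $D_G\Psi$ near $q=0$. Indeed, the theorem then applies to $P(q)=(\Psi(q),N,D)$. Integrating the tame estimate for $DQ$ along a segment from zero gives [3].

### The geometry of the level curves

Write $\kappa=\varepsilon^3$, and set $\xi_1=2|\log\varepsilon|$ and $\xi_+=\xi_1+4/\varepsilon$. We multiply the $\pi_n$ by constants of modulus comparable to $n^{1/2}$, which is a tame change of coordinates. Green's identity then gives
$$D_G\Psi\,\dot G=Z\big(\dot G(V)+(N+G)'(V)\dot V\big).\tag{10}$$
Here $\dot V$ solves the linearized equation with zero data, and
$$Z_1(\mathcal F)=\iint \mathcal F\,e^{-\kappa(\xi-\xi_1)}\cos\theta\,d\xi\, d\theta,\qquad Z_n(\mathcal F)=\frac{(1-ik_n)^{1/2}}{\sqrt{2\pi}\,\varepsilon}\iint \mathcal F\,e^{ik_n(\xi-\xi_1)-in\theta}\,d\xi\, d\theta .$$

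We write $\hat H(k)=\int H(s)e^{iks}ds$. By dilating a bump, fix $L$ and a function $0\le\chi\in C_c^\infty((0,L))$ with
$$\hat\chi(0)=1,\qquad|\hat\chi(k)|\le10^{-3}k^{-2}.$$
From now on $o(1)$ refers to $\varepsilon\to0$, with $L$ and $\chi$ fixed.

Introduce the variables
$$y=\xi-\xi_1-\theta/\omega,\qquad\vartheta=\theta/\varepsilon,\qquad U=\varepsilon^{-2}(V+\varepsilon^{2\kappa}).$$
The lines $y=\mathrm{const}$ are light rays. Let $I$ be the interval of values of $V$ corresponding to $e^{-L-1}\le U\le2$. At $q=0$,
$$U=e^{-y-\varepsilon\vartheta/\omega}+R_\varepsilon(\varepsilon y,\vartheta),\qquad R_\varepsilon(u,\vartheta)=\varepsilon^{2\kappa-2}\big(1-e^{-\varepsilon^2u-\varepsilon^4\vartheta/\omega}\cos\varepsilon\vartheta\big).\tag{11}$$
Note that $R_\varepsilon\to u+\vartheta^2/2$ in $C^\infty_{\rm loc}$. It follows that $U>3$ for $\xi\ge\xi_+$. It also follows that, for $\xi\geq-1$ and $|\theta|\le\pi$, the set $\{U\le2\}$ lies in the interior of
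$$\mathcal R=\{-2\le y\le3/\varepsilon,\ |\vartheta|\le3\}.$$

On $\mathcal R$ we have $U_\vartheta=\vartheta+o(1)$ and $U_{\vartheta\vartheta}=1+o(1)$. So $U$ has a unique, nondegenerate minimum on each ray. Its value $c(y)$ satisfies
$$c=e^{-y}+\varepsilon y+o(1),\qquad c'=-(1+o(1))e^{-y}+(1+o(1))\varepsilon .\tag{12}$$

We now label each level by the first ray tangent to it. Fix a smooth function $\ell_0$ on $\mathbb R$, with $\ell_0'<0$, that equals $-\log$ on $[e^{-L-4},e^2]$. Fix a cutoff $\beta_1$ equal to one on $[e^{-L-2},e]$ and supported in $(e^{-L-3},e^{3/2})$. With $c^{-1}$ the inverse of $c$ on $[-2,L+4]$, put
$$\ell=\beta_1c^{-1}+(1-\beta_1)\ell_0,\qquad S=\ell(U),\qquad S_*(y)=\ell(c(y)).$$
Then $\ell\to\ell_0$ smoothly. On each ray there is a smooth increasing Morse coordinate $\tau(\vartheta)$ with
$$S=S_*(y)-\tau^2.$$
This coordinate and its inverse have derivatives bounded uniformly in $\varepsilon$. By [11], $\partial_y^j\partial_\vartheta^iS=O(e^{-y}+\varepsilon^j)$ for $j\ge1$.

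By [12], the rays with $S_*\ge0$ fall into three classes:

- *Inner rays:* $0\le y\le L+1$. Here $S_*(y)=y$ exactly, and $e^{S/2}\vartheta_\tau=\sqrt2+o(1)$ at $\tau=0$.
- *Middle rays:* $S_*(y)>L+1$.
- *Outer rays:* the remaining ones. They form an interval on which $y\asymp1/\varepsilon$ and $-S_*'\asymp\varepsilon$.

For $q\ne0$ we define $c,\ell,S$ in the same way from the actual solution $V$. We restrict $q$ to a neighborhood of zero, depending on $\varepsilon$, in which these properties persist, including the bounds on derivatives up to order six. The map $q\mapsto\ell$ is smooth tame, since it is built from compositions and inversions [H, II.2].

### The sophons

For $h\in\mathfrak s$ define
$$H(s)=\chi(s)\Big(h_1+2\operatorname{Re}\sum_{n\ge2}h_ne^{-ik_ns}\Big).$$
Let $E_qh$ be the function $e^{\ell(U)/2}H(\ell(U))$ of the field value $V$. It is supported in $I$. We will invert the smooth tame family
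$$\mathcal M_q=D_G\Psi(q)\,E_q:\mathfrak s\to\mathfrak s .$$

**Lemma 3:** For small $\varepsilon$, for $q$ near zero, and for every integer $\sigma\ge2$,
$$\|\mathcal M_qh-h\|_{\sigma-1/2}\le\tfrac12\|h\|_{\sigma-1/2}+C_\sigma\big(\|h\|_{\sigma-1}+\|q\|_{\sigma+r_0}\|h\|_1\big).\tag{13}$$
Here $r_0$ is fixed, and the smallness conditions do not depend on $\sigma$. For $q=0$ and $\sigma=2$, the constant is independent of $\varepsilon$.

*Proof.* Call a quantity *lower order* if it is bounded by the last term of [13], with the stated uniformity. Constants $C$ without a subscript, and terms $o(1)$, are independent of $\sigma$.

*The sequence and its profile.* The frequencies $0,\pm k_n$ are $\frac12$-separated. So the matrix $\hat\chi(k-k')$ indexed by them has off-diagonal row and column sums below $1/50$. We use Schur's test, Leibniz's rule, and the inequality
$$\big||k|^p-|k'|^p\big|\le C_p\langle k'\rangle^{p-1}\langle k-k'\rangle^p\qquad(p\ge1).$$
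They give $\|H\|_{H^j}\le C_j\|h\|_j$ and
$$\|H^{(\sigma)}\|_{H^{-1/2}}\le C\|h\|_{\sigma-1/2}+C_\sigma\|h\|_{\sigma-1},\tag{14}$$
$$\Big(\sum_{n\ge2}k_n^{2\sigma-1}|\hat H(k_n)-h_n|^2\Big)^{1/2}\le\tfrac1{10}\|h\|_{\sigma-1/2}+C_\sigma\|h\|_{\sigma-1}.\tag{15}$$

*Integrals along rays.* For a function of $y$, put $[\![T]\!]=\sum_{j\in\mathbb Z}\|T\|_{L^2(j,j+1)}$. Bessel's inequality for separated frequencies, applied on each unit interval, gives
$$\Big(\sum_{n\ge2}|\hat T(k_n)|^2\Big)^{1/2}\le C[\![T]\!].\tag{16}$$
On the outer rays, the Cauchy–Schwarz inequality and a change of variable give
$$[\![\mathbf 1_{\rm outer}\,\Phi(S_*)]\!]\le C\varepsilon^{-1}\|\Phi\|_{L^2(0,L+1)}.\tag{17}$$
For $\psi\in L^2$ supported in $[0,L]$, we claim that
$$\Big[\!\!\Big[(e^{-y}+\varepsilon)\int|\psi(S)|\,d\vartheta\Big]\!\!\Big]\le C\|\psi\|_{L^2}.\tag{18}$$
The integral is at most $C\Phi(S_*)$, where $\Phi=|\psi|*s_+^{-1/2}$. This function vanishes for $s<0$. Its norms in $L^2(0,L+1)$ and $L^\infty(L+1,\infty)$ are at most $C\|\psi\|_{L^2}$. These two bounds treat the inner and middle rays, and [17] treats the outer rays. This proves [18].

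*The principal term.* Put
$$\mathcal F=(E_qh)(V)=e^{S/2}H(S),\qquad T(y)=\int\mathcal F\,d\vartheta .$$
Differentiate $T$ in $y$ a total of $\sigma$ times. By [18] and interpolation, the terms containing $H^{(j)}$ with $j<\sigma$ are lower order in $[\![\cdot]\!]$. The remaining term is
$$\int H^{(\sigma)}(S_*-\tau^2)\,b(y,\tau)\,d\tau,\qquad b=e^{S/2}S_y^\sigma\,\vartheta_\tau .$$

Write $b=b(y,0)e^{-\tau^2}+\tau b_1$, so that $|\partial_\tau b_1|\le C_\sigma(e^{-y}+\varepsilon)$. After integration by parts, the second summand contributes
$$\tfrac12\int H^{(\sigma-1)}(S_*-\tau^2)\,\partial_\tau b_1\,d\tau,$$
which is lower order by [18]. The first summand contributes $b(y,0)\,(\Lambda H^{(\sigma)})(S_*(y))$, where
$$\Lambda H(s)=\int_{\mathbb R} H(s-\tau^2)e^{-\tau^2}d\tau,\qquad\widehat{\Lambda H}(k)=\sqrt\pi\,(1-ik)^{-1/2}\hat H(k).$$
We examine this contribution on each class of rays.

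On the inner rays, $S_y=S_*'=1$ at $\tau=0$. So $b(y,0)=\sqrt2+o(1)$, independently of $\sigma$. This is why $\ell$ must be adapted to the actual solution.

For $s\ge L+1$, the derivatives can be moved onto the kernel of $\Lambda$. This gives $|\Lambda H^{(\sigma)}(s)|\le C_\sigma e^{-s}\|H\|_{L^2}$. Hence the middle rays contribute a lower order term. So does the part of $\Lambda H^{(\sigma)}(y)$ in $y\ge L+1$.

On the outer rays, $|b(y,0)|\le C(C\varepsilon)^\sigma\le C^3\varepsilon^2$. By [17], their contribution is $O(\varepsilon)\|H^{(\sigma)}\|_{H^{-1/2}}$.

Altogether,
$$[\![\partial_y^\sigma(T-\sqrt2\,\Lambda H)]\!]\le o(1)\|H^{(\sigma)}\|_{H^{-1/2}}+\text{lower order}.\tag{19}$$

*The moments.* For $n\ge2$,
$$Z_n(\mathcal F)=\frac{(1-ik_n)^{1/2}}{\sqrt{2\pi}}\iint\mathcal F\,e^{ik_ny}e^{i\varepsilon d_n\vartheta}\,dy\,d\vartheta,\qquad d_n=\frac{k_n}\omega-n=O(k_n^{-1}).\tag{20}$$
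Expand the last exponential in its power series. Every nonconstant term gains a factor $k_n^{-1}$. Integrating by parts $\sigma-1$ times in $y$ and using [16] and [18], we find that the sum of these terms is lower order in $\|\cdot\|_{\sigma-1/2}$.

The constant term is $(2\pi)^{-1/2}(1-ik_n)^{1/2}\hat T(k_n)$. By [14], [15], [16] and [19], this sequence differs from $(h_n)_{n\ge2}$ by at most $(\frac1{10}+o(1))\|h\|_{\sigma-1/2}$, plus lower order terms.

The first component satisfies $|Z_1(\mathcal F)|\le C\|H\|_\infty\le C\|h\|_1$, so it is lower order, as is $h_1$.

It remains to treat the second term in [10], which vanishes at $q=0$. Since $dS\ne0$ on $\{0\le S\le L\}$, the norm $\|\mathcal F\|_{H^{\sigma-1}}$ is lower order. The energy inequality gains one derivative, so $\|(N+G)'(V)\dot V\|_{L^2_\xi H^\sigma_\theta}$ is lower order too. By Parseval's identity, this controls the corresponding $\|Z(\cdot)\|_{\sigma-1/2}$. ∎

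### Invertibility

Let $\mathfrak h^p$ be the completion of $\mathfrak s$ in $\|\cdot\|_p$.

**Lemma 4:** For small $\varepsilon$, the operator $\mathcal M_0$ is injective on $\mathfrak h^{3/2}$.

*Proof.* Suppose not. Then there are null vectors of norm one along a sequence $\varepsilon\to0$. By [13], their $\mathfrak h^1$ norms are bounded below. By compactness, a subsequence converges in $\mathfrak h^1$ to some $h\ne0$.

Each component of $\mathcal M_0$ is bounded on $\mathfrak h^1$ uniformly in $\varepsilon$. For $n\ge2$ this follows from one integration by parts in [20] and from [18]. It therefore suffices to compute the limit of each component on finitely supported sequences.

For such a sequence, $S\to-\log(e^{-y}+\vartheta^2/2)$ locally on the support of $\mathcal F$. Hence
$$T(y)\to\sqrt2\int_{s<y}H(s)\,(1-e^{s-y})^{-1/2}\,ds .$$
Integrate twice by parts in [20]. Since $|\partial_y^2\mathcal F|\le C(e^{-y}+\varepsilon^2)$ and $y\le3/\varepsilon$, we may pass to the limit. We use the beta integral
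$$\int_0^\infty e^{iks}(1-e^{-s})^{-1/2}ds=\frac{\sqrt\pi\,\Gamma(-ik)}{\Gamma(\frac12-ik)},\qquad\operatorname{Im}k>0,$$
whose right side is finite and nonzero for real $k\ne0$. It shows that the $n$th component tends to a nonzero multiple of $\hat H(k_n)$, where now $k_n=\sqrt{n^2-1}$.

The substitution $u=\varepsilon y$ shows that the first component tends to
$$\int_0^\infty\!\!\int_{\mathbb R}(u+\vartheta^2/2)^{-1/2}\,H\big(-\log(u+\vartheta^2/2)\big)\,d\vartheta\,du.\tag{21}$$

All these limits vanish on $h$. From $\hat H(k_n)=0$ for $n\ge2$ we get
$$\sum_{n\ge2}|h_n|\le\frac1{50}\Big(|h_1|+2\sum_{n\ge2}|h_n|\Big).$$
Thus $h_1\ne0$ and $H/h_1\ge\chi/2$. But then [21] is nonzero, a contradiction. ∎

Fix such an $\varepsilon$. For $q$ near zero we claim that
$$\|h\|_{3/2}\le C'\|\mathcal M_qh\|_{3/2}.\tag{22}$$
If not, take $q_j\to0$ and unit vectors $h^j$ with $\mathcal M_{q_j}h^j\to0$. By [13] and compactness, a subsequence has a nonzero limit in $\mathfrak h^1$, which belongs to $\mathfrak h^{3/2}$. Each component of $\mathcal M_qh$ is continuous in $q$ and $h\in\mathfrak h^1$. So the limit is a null vector of $\mathcal M_0$, contrary to Lemma 4.

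By [13], the operators $1+t(\mathcal M_q-1)$, $0\le t\le1$, are semi-Fredholm on each $\mathfrak h^{\sigma-1/2}$. Their index is therefore zero. By [22], $\mathcal M_q$ is invertible on all these spaces, and hence on $\mathfrak s$. Interpolating the lower order term in [13] and using [22], we obtain the tame estimate
$$\|\mathcal M_q^{-1}z\|_{\sigma-1/2}\le C_\sigma\big(\|z\|_{\sigma-1/2}+\|q\|_{\sigma+r_0}\|z\|_{3/2}\big).$$

The resolvent identity now shows that the inverse family is continuous. A continuous tame inverse of a smooth tame linear family is smooth tame [H, Theorem II.3.1.1]. Thus $E_q\mathcal M_q^{-1}$ is the required right inverse of $D_G\Psi$. This proves Theorem 3, and with it Theorem 2. ∎

### Open questions and conjectures

1. Can the golden rule fail to all orders for a kink with an internal mode when $W$ is real-analytic? Our sophons accumulate at the vacua, so the present method cannot produce such an example.
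2. Do the wobbling kinks $\phi_j$ attract open sets of odd data? One may expect a slightly larger vibration to radiate until it reaches the amplitude $a_j$, and then to stop.
3. Can the internal modes of vortices or monopoles be protected from damping in the same way?

### References

[AMP] M. A. Alejo, C. Muñoz, J. M. Palacios, On asymptotic stability of the sine-Gordon kink in the energy space. *Comm. Math. Phys.* 402 (2023).

[BIK] A. Bensoussan, C. Iliine, A. Komech, Breathers for a relativistic nonlinear wave equation. *Arch. Ration. Mech. Anal.* 165 (2002).

[BMW] B. Birnir, H. P. McKean, A. Weinstein, The rigidity of sine-Gordon breathers. *Comm. Pure Appl. Math.* 47 (1994).

[CDKP] G. Chen, G. Y. Diebou, A. Kairzhan, F. Pusateri, Global dynamics for the 1d quartic Klein-Gordon equation with an internal mode. arXiv:2610.06456.

[CG] D. Cyncynates, T. Giurgica-Tiron, The structure of the oscillon: the dynamics of attractive self-interaction. arXiv:2104.02069.

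[CL] G. Chen, J. Lührmann, Asymptotic stability of the sine-Gordon kink. Preprint (2024).

[CLL] G. Chen, J. Liu, B. Lu, Long-time asymptotics and stability for the sine-Gordon equation. arXiv:2009.04260.

[CLY] G. Chen, Y. Li, Z. Yang, Asymptotic stability of moving kinks with an internal mode. arXiv:2611.13279.

[D] J. Denzler, Nonpersistence of breather families for the perturbed sine Gordon equation. *Comm. Math. Phys.* 158 (1993).

[FSW] C. L. Fefferman, J. Shapiro, M. I. Weinstein, Quantum tunneling and its absence in deep wells and strong magnetic fields. arXiv preprint (December 2024).

[H] R. S. Hamilton, The inverse function theorem of Nash and Moser. *Bull. Amer. Math. Soc.* 7 (1982).

[HPW] D. B. Henry, J. F. Perez, W. F. Wreszinski, Stability theory for solitary-wave solutions of scalar field equations. *Comm. Math. Phys.* 85 (1982).

[KK] E. Kopylova, A. Komech, On asymptotic stability of kink for relativistic Ginzburg–Landau equations. *Arch. Ration. Mech. Anal.* 202 (2011).

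[KM] M. Kowalczyk, Y. Martel, Kink dynamics under odd perturbations for (1+1)-scalar field models with one internal mode. arXiv preprint (2022).

[KMM] M. Kowalczyk, Y. Martel, C. Muñoz, Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space. *J. Amer. Math. Soc.* 30 (2017).

[KMMV] M. Kowalczyk, Y. Martel, C. Muñoz, H. Van Den Bosch, A sufficient condition for asymptotic stability of kinks in general (1+1)-scalar field models. *Ann. PDE* 7 (2021).

[LS] J. Lührmann, W. Schlag, Asymptotic stability of the sine-Gordon kink under odd perturbations. *Duke Math. J.* 172 (2023).

[Se] H. Segur, Wobbling kinks in $\phi^4$ and sine-Gordon theory. *J. Math. Phys.* 24 (1983).

[Si] I. M. Sigal, Non-linear wave and Schrödinger equations I. Instability of periodic and quasiperiodic solutions. *Comm. Math. Phys.* 153 (1993).

[SW] A. Soffer, M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations. *Invent. Math.* 136 (1999).

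[We] A. Weinstein, Periodic nonlinear waves on a half-line. *Comm. Math. Phys.* 99 (1985).
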